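\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\operatorname*{\mathbb{E}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Disc}{\operatorname{Disc}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}

\title[Roots to prime moduli, up to a logarithm]{The roots of an irreducible polynomial to prime moduli, up to a logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Duke, Friedlander and Iwaniec, and T\'oth, proved that the roots of an irreducible quadratic polynomial are equidistributed to prime moduli.

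We prove this for an irreducible polynomial $f$ of any degree $d\ge2$ up to a logarithmic cofactor: the roots are equidistributed to the moduli $\ell p$, where $p\le x$ and $\ell\le(\log x)^{1+\epsilon}$ are primes. The same method reduces Hooley's bound for the Weyl sums over all moduli to $x\log\log x/\log x$, and shows that $f(n)$ has a prime factor larger than $x^{1+c}$ for more than half of the integers $n\in(x,2x]$, with $c=\exp(-O(d^2))$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\subsection{Historical overview}
Let $f\in\Z[X]$ be irreducible of degree $d\ge2$. Whether $f$ takes infinitely many prime values is unknown in every case. Two classical substitutes ask how large the prime factors of $f(n)$ are, and how the roots of $f$ are distributed modulo primes. They are closely related, since a modulus $q>x$ divides some $f(n)$ with $n\le x$ only if $f$ has a small root modulo $q$.

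The first problem goes back to Chebyshev. Write $P^+(n)$ for the largest prime factor of $n$, and $P(x,f)=\max_{n\le x}P^+(f(n))$. For general $f$ Tenenbaum \cite{Ten} obtained
$$P(x,f)\gg x\exp\big((\log x)^{2-\log4-\epsilon}\big).$$
A bound $x^{1+c}$ was proved by Hooley \cite{H67} for $X^2+1$, by Heath-Brown \cite{HB} for $X^3+2$, by Dartyge \cite{Dar}, La Bret\`eche \cite{Bre} and Dartyge and Maynard \cite{DM} for several classes of quartics, and by Ermoshin \cite{Erm} for all monic cubics.

Very recently Hu \cite{Hu} and Lee \cite{Lee} independently reached arbitrary degree. They show that
$$P^+(f(n))>n^{1+c}$$
for a positive proportion of $n$. In Lee's explicit version, both $c$ and the proportion are of size $\exp(-(\log4+o(1))d^4)$.

The second problem concerns the Weyl sums
$$\rho_h(q)=\sum_{\substack{\nu\bmod q\\ f(\nu)\equiv0\bmod q}}e\Big(\frac{h\nu}{q}\Big),\qquad h\neq0.$$
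In 1964 Hooley \cite{H64} proved that the fractions $\nu/q$ are equidistributed when $q$ runs over all integers, with the bound
$$\sum_{q\le x}\rho_h(q)\ll_h\frac{x(\log\log x)^{O(1)}}{(\log x)^{(d-\sqrt d)/d!}}.$$
His argument rests on the Chinese remainder theorem and needs moduli with many prime factors, see Kowalski and Soundararajan \cite{KS}.

Prime moduli are much harder. For $d=2$ the equidistribution of $\nu/p$ is a theorem of Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{Toth}. We know of no such theorem in the literature for $d\ge3$. Welsh \cite{Wel} discusses the obstacles to extending the quadratic methods.

Our first result comes within a logarithm of prime moduli in every degree.

\begin{theorem}\label{t1}
Let $f\in\Z[X]$ be irreducible of degree $d\ge2$ and let $\epsilon>0$. There is $\delta=\delta(d,\epsilon)>0$ such that the following holds whenever
$$(\log x)^{1+\epsilon}\le L\le x^{1/d-\epsilon}.$$
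\begin{enumerate}
\item[(a)] The fractions $\nu/(\ell p)$, where $p\le x$ and $\ell\le L$ are distinct primes and $f(\nu)\equiv0\bmod\ell p$, have discrepancy $O(L^{-\delta})$.
\item[(b)] For all but $O(L^{1-\delta})$ primes $\ell\le L$, the fractions $\nu/p$, where $p\le x$ is a prime other than $\ell$ and $f(\ell\nu)\equiv0\bmod p$, have discrepancy $O(L^{-\delta})$.
\end{enumerate}
\end{theorem}

Part (b) is equidistribution to prime moduli for almost all of the polynomials $f(\ell X)$, in a family of only $(\log x)^{1+\epsilon}$ members. We cannot remove $\ell$, and we do not prove equidistribution to prime moduli for $f$ itself.

Next we raise the exponent of $\log x$ in Hooley's bound to $1$, allowing any bounded multiplicative weight, and we treat all products of two primes.

\begin{theorem}\label{t2}
Let $f\in\Z[X]$ be irreducible of degree $d\ge2$. Uniformly for $1\le|h|\le x^{1/2}$ and for multiplicative functions $g$ with $|g|\le1$, we have
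$$\sum_{q\le x}g(q)\rho_h(q)\ll\frac{x\log\log x}{\log x},\qquad\sum_{\substack{\ell p\le x\\ \ell<p}}\rho_h(\ell p)\ll\frac{x\log\log\log x}{\log x}.$$
In particular the roots of $f$ are equidistributed modulo products of two primes.
\end{theorem}

For general $g$ the first bound is sharp up to the factor $\log\log x$. Indeed, suppose that $f$ has exactly one root modulo a positive proportion of the primes, as $X^3+2$ does. A suitable $g$, vanishing on all prime powers except the primes in $(x/2,x]$, then makes the sum $\gg x/\log x$.

Finally, in Chebyshev's problem we replace the positive proportion by a majority, and improve the exponent at the same time.

\begin{theorem}\label{t3}
There is an absolute constant $C$ with the following property. If $f\in\Z[X]$ is irreducible of degree $d\ge2$ and $x$ is large, then for more than half of the integers $n\in(x,2x]$ we have
$$P^+(f(n))>x^{1+c},\qquad c=\exp(-Cd^2).$$
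\end{theorem}

\subsection{Notation}
The letters $p$ and $\ell$ denote primes, and $m\sim M$ means $M<m\le2M$. We put $e(t)=\exp(2\pi it)$, $e_q(t)=e(t/q)$ and $\psi(t)=t-\lfloor t\rfloor-1/2$. A bar over an integer denotes its inverse modulo the relevant denominator, and $\E$ denotes an average. The number of distinct prime factors of $q$ is $\omega(q)$.

We may assume that the leading coefficient $a$ of $f$ is positive. A \emph{root} is a pair $(m,\mu)$ with $0\le\mu<m$ and $f(\mu)\equiv0\bmod m$, and $\rho(m)$ is the number of roots with modulus $m$. The discrepancy of finitely many points modulo $1$ is the largest difference between the length of an interval and the proportion of the points lying in it.

Implied constants and the word ``large'' may depend on $f$ and on the fixed parameters, such as $\epsilon$. The letter $C$ denotes absolute constants.

\subsection{Description of the method}
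All three theorems follow from one estimate, which holds for individual roots outside a very small set.

\begin{theorem}\label{t4}
Let $0<\epsilon\le1/2$ and $\delta=\exp(-Cd^2/\epsilon)$, with $C$ a suitable absolute constant. Suppose that $M$ is large, $1\le|h|\le M$ and
\begin{equation}\label{range}
(\log M)^{1+\epsilon}\le N\le M^{(1-\epsilon)/d}.
\end{equation}
For each prime $\ell\sim N$ let $\nu_\ell$ be any residue modulo $\ell$ and let $|\beta_\ell|\le1$. Then for all but $O(M^{1-\delta})$ roots $(m,\mu)$ with $m\sim M$ we have
\begin{equation}\label{main}
\Big|\sum_{\ell\in I,\ \ell\nmid m}\beta_\ell\,e\Big(\frac{h\xi}{m\ell}+\frac z\ell\Big)\Big|\le N^{1-\delta}
\end{equation}
for all intervals $I\subset(N,2N]$ and all real $|z|\le M$. Here $\xi$ is defined by $\xi\equiv\mu\bmod m$ and $\xi\equiv\nu_\ell\bmod\ell$.
\end{theorem}

\begin{remark}
The lower limit in \eqref{range} is essentially best possible. If $N\le\frac13\log M$, the product of the primes $\ell\sim N$ is less than $M$. For every root, the Chinese remainder theorem then provides an integer $z$ which brings each phase in \eqref{main} within $1/\ell$ of an integer.
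\end{remark}

As in Heath-Brown's work, we attach to each root an algebraic integer $t+\gamma$ of size $T\asymp M^{1/d}$. We fix $\gamma$ and let $t\in\Z$ vary. The exponential then factors as
$$e\Big(\frac{h\xi}{m\ell}\Big)=\phi_\ell(t)\cdot e\Big(\frac{w\bar\ell}{\Delta}+\frac{z_0}{\ell}\Big).$$
Here $\phi_\ell$ is the exponential of a rational function modulo $\ell$, the integer $\Delta\ll T^{d(d-1)/2}$ depends only on $\gamma$, and $w,z_0$ depend on the root. We take this factorization from Lee \cite[Lemmas 3.1 and 3.2]{Lee}, where $m$ is prime.

The difficulty is the second factor, whose modulus is far too large for a sum over $t$. Lee uses in place of $\ell$ a product of many primes which exceeds $\Delta$, and pairs products that are congruent modulo $\Delta$. This is not possible for a single prime $\ell$, least of all for one of logarithmic size.

We use only that the second factors, as functions of $\ell$, lie in a family of size $T^{O(1)}$ which hardly grows under multiplication. A first application of H\"older's inequality multiplies $2j$ of them together. This costs almost nothing, and it raises any saving in the sum over $t$ to the power $2j$. For large $j$ we can therefore afford to sum over the whole family. The double use of H\"older's inequality is familiar from Vinogradov's method and from Karatsuba's work on short Kloosterman sums \cite{Kar}. In the form below, no congruence modulo $\Delta$ has to be counted.

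\begin{lemma}\label{amp}
Let $\cT$ and $\cL$ be finite sets with $\#\cL\le N$. For $\ell\in\cL$ let $\phi_\ell$ be a complex function on $\cT$ and let $|\beta_\ell|\le1$. Let $\cX$ be a finite set of functions on $\cL$ bounded by $1$, and let $\cX^{(j)}$ be the set of functions $\chi_1\cdots\chi_j\overline{\chi_{j+1}\cdots\chi_{2j}}$ with $\chi_i\in\cX$. For $\eta>0$ put
$$E=\Big\{t\in\cT:\ \max_{\chi\in\cX}\Big|\sum_{\ell\in\cL}\beta_\ell\phi_\ell(t)\chi(\ell)\Big|\ge\eta N\Big\}.$$
Then for all integers $j,k\ge1$ we have
$$\Big(\frac{\#E}{\#\cT}\Big)^{2j}\eta^{4jk}\le\frac{\#\cX^{(j)}}{N^{2k}}\sum_{\ell_1,\dots,\ell_{2k}\in\cL}\Big|\E_{t\in\cT}\prod_{i=1}^k\phi_{\ell_i}(t)\overline{\phi_{\ell_{k+i}}(t)}\Big|^{2j}.$$
\end{lemma}

\begin{proof}
We may assume that $E$ is not empty. For $t\in E$ choose $\chi_t\in\cX$ attaining the maximum, and a number $c_t$ of modulus $1$ which makes the sum positive. Averaging over $E$ gives
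$$\eta\le\frac1N\sum_{\ell\in\cL}\Big|\E_{t\in E}c_t\phi_\ell(t)\chi_t(\ell)\Big|.$$
For $\mathbf t\in\cT^{2j}$ put $\Phi_\ell(\mathbf t)=\prod_{i\le j}\phi_\ell(t_i)\overline{\phi_\ell(t_{j+i})}$. We apply H\"older's inequality in $\ell$ and expand the power, obtaining
$$\eta^{2j}\le\E_{\mathbf t\in E^{2j}}\Big|\frac1N\sum_{\ell\in\cL}\Phi_\ell(\mathbf t)\chi_{\mathbf t}(\ell)\Big|$$
with some $\chi_{\mathbf t}\in\cX^{(j)}$. Now we apply H\"older's inequality in $\mathbf t$. By positivity we may then extend $E$ to $\cT$ and sum over all of $\cX^{(j)}$, so that
$$\eta^{4jk}\le\Big(\frac{\#\cT}{\#E}\Big)^{2j}\sum_{\chi\in\cX^{(j)}}\ \E_{\mathbf t\in\cT^{2j}}\Big|\frac1N\sum_{\ell\in\cL}\Phi_\ell(\mathbf t)\chi(\ell)\Big|^{2k}.$$
After expanding the last power, the average over $\mathbf t$ splits into $j$ copies of the average over $t$ in the statement and $j$ copies of its conjugate. Since $|\chi|\le1$, the lemma follows.
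\end{proof}

So it suffices to save some power of $T$, however small, in the average over $t$. Its modulus $\ell_1\cdots\ell_{2k}$ has only small prime factors, and the $q$-van der Corput method applies.

\section{Auxiliary lemmas}
\subsection{Counting roots}
The function $\rho$ is multiplicative, $\rho(p)\le d$, and $\rho(p^k)\ll1$ by a theorem of Nagell \cite{Nag}. The prime ideal theorem gives
\begin{equation}\label{pit}
\sum_{p\le y}\rho(p)=(1+o(1))\frac y{\log y},\qquad\sum_{p\le y}\frac{\rho(p)\log p}p=\log y+O(1),
\end{equation}
and hence, for some constant $c_f$,
\begin{equation}\label{mertens}
\sum_{p\le y}\frac{\rho(p)}p=\log\log y+c_f+o(1).
\end{equation}
If $\lambda$ is multiplicative and $0\le\lambda\le\rho$, then \cite[Theorem 01]{HT} gives
\begin{equation}\label{ht}
\sum_{q\le y}\lambda(q)\ll\frac y{\log y}\exp\Big(\sum_{p\le y}\frac{\lambda(p)}p\Big).
\end{equation}
In particular $\sum_{q\le y}\rho(q)\ll y$.

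We also need the inequalities of Erd\H{o}s--Tur\'an and Koksma \cite[Chapter 2]{KN}. If $u_1,\dots,u_n$ have discrepancy $\mathcal D$, then for any $H\ge1$
\begin{equation}\label{et}
\Big|\sum_{i\le n}\psi(u_i)\Big|\ll n\mathcal D\ll\frac nH+\sum_{1\le h\le H}\frac1h\Big|\sum_{i\le n}e(hu_i)\Big|.
\end{equation}

\subsection{The roots of $f$ modulo $m$}\label{s22}
Let $\theta$ be a zero of the monic polynomial $F(X)=a^{d-1}f(X/a)$, and put $T=\lceil(2M)^{1/d}\rceil$. We consider the elements
\begin{equation}\label{gamma}
\gamma=c_1\theta+\dots+c_{d-1}\theta^{d-1},\qquad c_i\in\Z,\quad|c_i|\le T.
\end{equation}
For such $\gamma$ let $n_\gamma(X)=N_{\Q(\theta)/\Q}(X+\gamma)$, a monic polynomial of degree $d$. Let $D_\gamma$ be the determinant of $1,\gamma,\dots,\gamma^{d-1}$ in the basis $1,\theta,\dots,\theta^{d-1}$. Then
\begin{equation}\label{disc}
\Disc(n_\gamma)=D_\gamma^2\Disc(F),\qquad D_\gamma\ll T^{d(d-1)/2}.
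\end{equation}

The determinant is a polynomial in the $c_i$, equal to $1$ at $\gamma=\theta$. Hence it vanishes for only $O(T^{d-2})$ of the elements \eqref{gamma}. For the others, Cramer's rule gives $G_\gamma\in\Z[X]$ of degree less than $d$ such that
\begin{equation}\label{G}
G_\gamma(\gamma)=|D_\gamma|\,\theta.
\end{equation}
Since $\gamma^i$ has coordinates $O(T^i)$, the coefficient of $X^i$ in $G_\gamma$ is $O(T^{d(d-1)/2-i})$. We put $\Delta_\gamma=a|D_\gamma|$.

The following is Lemma 3.1 of \cite{Lee}, adapted to composite moduli.

\begin{lemma}\label{param}
To each root $(m,\mu)$ with $m\sim M$ we can attach an element $\gamma$ as in \eqref{gamma} and integers $t,u$ such that
$$|t|\le T,\qquad n_\gamma(t)=um,\qquad0<|u|\ll1,$$
and, if $D_\gamma\ne0$,
$$\Delta_\gamma\mu\equiv G_\gamma(-t)\bmod m.$$
Each triple $(\gamma,t,u)$ is attached to $O(1)$ roots.
\end{lemma}

\begin{proof}
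The map $\theta\mapsto a\mu$ defines a surjective ring homomorphism $\Z[\theta]\to\Z/m\Z$. Let $\mathfrak a$ be its kernel. There are $(T+1)^d>m$ elements of $\Z[\theta]$ with coordinates in $[0,T]$, so two of them have the same image. Write their difference as $\alpha=t+\gamma$.

The subgroup $\alpha\Z[\theta]$ lies in $\mathfrak a$ and has index $|n_\gamma(t)|\ll T^d$ in $\Z[\theta]$. Thus $n_\gamma(t)=um$ with $|u|=[\mathfrak a:\alpha\Z[\theta]]\ll1$. The homomorphism sends $\gamma$ to $-t$, and applying it to \eqref{G} gives the congruence.

Finally, a triple determines $m$. It leaves $O(1)$ choices for $\mathfrak a$, because $\alpha\Z[\theta]\subset\mathfrak a\subset u^{-1}\alpha\Z[\theta]$. The ideal $\mathfrak a$ determines $a\mu$ modulo $m$, which leaves at most $a$ choices for $\mu$.
\end{proof}

\subsection{Elimination of $m$ from the denominator}
Fix $h$ and the residues $\nu_\ell$ as in Theorem \ref{t4}. Fix also $\gamma$ and $u$ with $D_\gamma\ne0$, and drop the subscript $\gamma$. For a prime $\ell\nmid hu\Delta\Disc(F)$ define
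\begin{equation}\label{phi}
\phi_\ell(t)=e_\ell\Big(hu\big(\nu_\ell-\overline\Delta G(-t)\big)\overline{n(t)}\Big)
\end{equation}
if $\ell\nmid n(t)$, and $\phi_\ell(t)=0$ otherwise.

We call a function modulo $\ell$ \emph{admissible} if it equals $e_\ell(A(t)\overline{B(t)})$ when $B(t)\ne0$ and vanishes when $B(t)=0$, where $A,B\in\F_\ell[X]$, $A\ne0$, $\deg A<\deg B=d$ and $B$ is squarefree. The conjugate of an admissible function is admissible.

\begin{lemma}\label{sep}
Each $\phi_\ell$ is admissible. If the root $(m,\mu)$ is attached to $(\gamma,t,u)$, then there are an integer $w$ and a real number $z_0\ll T^{d(d-1)/2}$, both independent of $\ell$, such that for all $\ell\nmid hu\Delta\Disc(F)$
$$\phi_\ell(t)\,e\Big(\frac{w\bar\ell}\Delta+\frac{z_0}\ell\Big)=\begin{cases}e\big(h\xi/(m\ell)\big)&\text{if }\ell\nmid m,\\0&\text{if }\ell\mid m.\end{cases}$$
\end{lemma}

\begin{proof}
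The polynomial $n$ is squarefree modulo $\ell$ by \eqref{disc}. Since $d\ge2$, the elements $1$ and $\theta$ are linearly independent in $\Z[\theta]/\ell\Z[\theta]$. So \eqref{G} shows that $G$ is not constant modulo $\ell$. Therefore $\phi_\ell$ is admissible, whatever the value of $\nu_\ell$.

As $n(t)=um$, we have $\ell\mid n(t)$ exactly when $\ell\mid m$. Suppose that $\ell\nmid m$. By Lemma \ref{param} the numbers
$$w_0=\frac{\Delta\mu-G(-t)}m,\qquad w_1=\frac{\Delta\xi-G(-t)}m$$
are integers. They satisfy
$$w_1\equiv w_0\bmod\Delta,\qquad w_1\equiv u\big(\Delta\nu_\ell-G(-t)\big)\overline{n(t)}\bmod\ell.$$
Hence
$$\frac\xi{m\ell}=\frac{w_1}{\Delta\ell}+\frac{G(-t)}{\Delta m\ell}\equiv\frac{w_1\overline\Delta}\ell+\frac{w_0\bar\ell}\Delta+\frac{G(-t)}{\Delta m\ell}\bmod1.$$
We take $w=hw_0$ and $z_0=hG(-t)/(\Delta m)$. The bound for $z_0$ follows from $|h|<m$.
\end{proof}

\subsection{A $q$-van der Corput estimate}
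The next lemma is a simple form of Theorem 2 of Heath-Brown \cite{HB}, see also \cite[Lemma 3.4]{Lee}. We include the proof, since our auxiliary factors are arbitrary periodic functions and our modulus may have an unbounded number of prime factors.

\begin{lemma}\label{vdc}
Fix $0<\epsilon\le1/2$ and an integer $J\ge1$, and put $\sigma=\epsilon2^{-J-5}$. Let $q_0$ be squarefree, with
$$T^{\epsilon/4}\le q_0\le T^{1-\epsilon/2}$$
and with all prime factors larger than $(3\cdot4^Jd)^4$. Let $\Psi_0=\prod_{\ell\mid q_0}K_\ell$, where $K_\ell$ is admissible modulo $\ell$. For $1\le i\le J$ let $\Psi_i$ be a function bounded by $1$, with a period $q_i\le T^{1-\epsilon/2}$ coprime to $q_0$. Then for large $T$
$$\Big|\sum_{|t|\le T}\Psi_0(t)\Psi_1(t)\cdots\Psi_J(t)\Big|\le T^{1-\sigma}.$$
\end{lemma}

\begin{proof}
Put $H=\lfloor T^{\epsilon/2}\rfloor$ and $\partial_sg(t)=g(t+s)\overline{g(t)}$. Let $g$ be bounded by $1$ and supported in $[-T,T]$, and let $\Psi$ be bounded by $1$ with period $q\le T/H$. Then
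$$H\sum_t\Psi(t)g(t)=\sum_t\Psi(t)\sum_{s=1}^Hg(t+sq),$$
and Cauchy's inequality gives
$$\Big|\frac1T\sum_t\Psi(t)g(t)\Big|^2\ll\frac1H+\E_{1\le s\le H}\Big|\frac1T\sum_t\partial_{sq}g(t)\Big|.$$
Differencing preserves periods, so we can use this $J$ times to remove $\Psi_1,\dots,\Psi_J$ in turn. If $S$ is the sum to be estimated, we get
$$\Big|\frac ST\Big|^{2^J}\ll\frac1H+\E_{1\le s_1,\dots,s_J\le H}\Big|\frac1T\sum_{t\in I_{\mathbf s}}\partial_{s_1q_1}\cdots\partial_{s_Jq_J}\Psi_0(t)\Big|$$
for certain intervals $I_{\mathbf s}\subset[-T,T]$. We cut $I_{\mathbf s}$ into complete periods modulo $q_0$ and use the Chinese remainder theorem. This gives
\begin{equation}\label{complete}
\Big|\frac ST\Big|^{2^J}\ll\frac1H+\frac{q_0}T+\E_{\mathbf s}\prod_{\ell\mid q_0}\Big|\E_{t\bmod\ell}\partial_{s_1q_1}\cdots\partial_{s_Jq_J}K_\ell(t)\Big|.
\end{equation}

Suppose that $\ell\nmid s_1\cdots s_J$. The rational function $A/B$ defining $K_\ell$ vanishes at infinity and has at least one pole in $\overline{\F}_\ell$, and its poles are simple. A nonempty set of fewer than $\ell$ points cannot be invariant under a nonzero translation in $\F_\ell$. So after each of the $J$ differencings at least one pole remains. In the end there are at most $2^Jd$ poles, all simple.

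For a rational function which vanishes at infinity and has between $1$ and $r$ poles, all simple, the complete exponential sum is at most $2r\sqrt\ell$ by Weil's bound \cite{Bom}. Our sum omits at most $2^Jd$ further points. Thus the factor at $\ell$ in \eqref{complete} is at most $3\cdot2^Jd\,\ell^{-1/2}$.

If $\ell\mid s_1\cdots s_J$, we bound this factor by $1$. Since
$$\E_{1\le s\le H}(q_0,s)^{1/2}\le\sum_{r\mid q_0}r^{-1/2}\le2^{\omega(q_0)},$$
the last term in \eqref{complete} is at most $(3\cdot4^Jd)^{\omega(q_0)}q_0^{-1/2}\le q_0^{-1/4}$. Altogether $|S/T|^{2^J}\ll T^{-\epsilon/16}$, which proves the lemma.
\end{proof}

\section{Bounding the sum over $\ell$}
Here we prove Theorem \ref{t4}. We keep $T$ from subsection \ref{s22} and put
$$K=\frac{16d^2}\epsilon,\qquad J=\lfloor16(K+1)\rfloor+1,\qquad\sigma=\epsilon2^{-J-5},$$
$$j=\Big\lceil\frac{2d^2}\sigma\Big\rceil,\qquad\delta_1=\frac{d^2}{4j(K+1)}.$$
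These depend only on $d$ and $\epsilon$. Let $k$ be the least integer with $N^k\ge T^K$. This parameter may grow with $M$. By \eqref{range} we have $N\le T^{1-\epsilon}$, so that
\begin{equation}\label{k}
T^K\le N^k\le T^{K+1}.
\end{equation}
In particular $k=o(\log M)$, and for large $M$
\begin{equation}\label{ksmall}
2e^4k\le\log M\le N^{1-\epsilon/2}.
\end{equation}

By Lemma \ref{param}, only $O(T^{d-1})$ roots are attached to an element with $D_\gamma=0$. We count them as exceptional. Now fix $\gamma$ and $u$ with $D_\gamma\ne0$. We apply Lemma \ref{amp} with $\eta=N^{-\delta_1}$, with the functions \eqref{phi}, and with
$$\cT=[-T,T]\cap\Z,\qquad\cL=\{\ell\sim N:\ \ell\nmid hu\Delta\Disc(F)\}.$$
For $\cX$ we take the set of functions
$$\chi(\ell)=\mathbf 1_I(\ell)\,e\Big(\frac{w\bar\ell}\Delta+\frac{z'}\ell\Big),$$
where $I\subset(N,2N]$ is an interval, possibly empty, $w$ is a residue modulo $\Delta$, and $z'$ is an integer with $|z'|\le T^{d^2}$.

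The elements of $\cX^{(j)}$ have the same shape, with $|z'|\le2jT^{d^2}$. Hence $\#\cX^{(j)}\ll N^2\Delta T^{d^2}$. As $2+d(d-1)/2<d^2$, for large $M$ we have
\begin{equation}\label{family}
\#\cX^{(j)}\le T^{2d^2}.
\end{equation}

We call a tuple $(\ell_1,\dots,\ell_{2k})$ degenerate if fewer than $k$ primes occur in it exactly once. Such a tuple has at most $r=\lfloor3k/2\rfloor$ distinct entries. The number of degenerate tuples is therefore at most
\begin{equation}\label{deg}
\Big(\frac{eN}r\Big)^rr^{2k}\le N^{2k}\Big(\frac{2e^4k}N\Big)^{k/2}\le N^{2k}N^{-\epsilon k/4}\le N^{2k}T^{-4d^2},
\end{equation}
by \eqref{ksmall} and \eqref{k}. For these tuples we bound the average over $t$ by $1$.

Now take a tuple which is not degenerate. We form $q_0$ from primes which occur exactly once. If $N\ge T^{\epsilon/4}$, we take a single one. Otherwise we multiply them together until the product reaches $T^{\epsilon/4}$, which is possible by \eqref{k}. In both cases $T^{\epsilon/4}\le q_0\le T^{1-\epsilon/2}$.

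The other distinct primes of the tuple are each at most $T^{1-\epsilon/2}$, and their product is at most $(2N)^{2k}\le T^{4(K+1)}$. Starting from these primes, we repeatedly multiply together two factors which are both at most $T^{1/4}$. At the end all the factors but one exceed $T^{1/4}$, so there are at most $J$ of them. None exceeds $T^{1-\epsilon/2}$, and all are coprime to $q_0$.

We group the functions $\phi_{\ell_i}$ accordingly, adding constant functions of period $1$ if necessary. Since $N\to\infty$, Lemmas \ref{sep} and \ref{vdc} apply and give
\begin{equation}\label{nondeg}
\Big|\E_{t\in\cT}\prod_{i=1}^k\phi_{\ell_i}(t)\overline{\phi_{\ell_{k+i}}(t)}\Big|^{2j}\le T^{-2j\sigma}\le T^{-4d^2}.
\end{equation}

We insert \eqref{family}, \eqref{deg} and \eqref{nondeg} in Lemma \ref{amp} and find
$$\Big(\frac{\#E}{\#\cT}\Big)^{2j}\eta^{4jk}\le2T^{-2d^2}.$$
By \eqref{k} and the choice of $\delta_1$ we have $\eta^{4jk}\ge T^{-d^2}$. Thus $\#E\ll T^{1-d^2/(2j)}$. We count the roots attached to a triple with $t\in E$ as exceptional. There are $O(T^{d-1})$ pairs $(\gamma,u)$, so the total number of exceptional roots is
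$$\ll M^{1-1/d}+M^{1-d/(2j)}.$$

It remains to consider a root attached to $(\gamma,t,u)$ with $t\notin E$. There are $O(\log M)$ primes $\ell\sim N$ outside $\cL$. For the others we use Lemma \ref{sep}, and we replace $z+z_0$ by the nearest integer $z'$. This changes each term by $O(1/N)$, and $|z'|\le T^{d^2}$ for large $M$. So the left side of \eqref{main} is at most
$$N^{1-\delta_1}+O(\log M)\ll N^{1-\delta_1}+N^{1-\epsilon/2}.$$
As $\delta_1\le\min(\epsilon/2,1/d,d/(2j))$, the theorem holds for every $\delta\le\delta_1/2$. Finally $\delta_1/2\ge\exp(-Cd^2/\epsilon)$, because $J\le300d^2/\epsilon$. \qed

\section{Treating the Weyl sums}
\subsection{Proof of Theorem \ref{t1}}
We may assume that $\epsilon\le1/2$. We first show that there is $\delta_2=\delta_2(d,\epsilon)>0$ such that
\begin{equation}\label{primes}
\sum_{\substack{(p,\mu)\text{ root}\\ p\le x}}\Big|\sum_{\ell\le L,\ \ell\ne p}\beta_\ell\,e\Big(\frac{h\xi}{p\ell}\Big)\Big|\ll\frac x{\log x}L^{1-\delta_2}
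\end{equation}
for $1\le h\le L$, for any residues $\nu_\ell$ and any $|\beta_\ell|\le1$.

We bound trivially the terms with $p\le x^{1-\epsilon/2}$ or $\ell\le L^{1-\epsilon/4}$, and split the others into dyadic ranges $p\sim M$, $\ell\sim N$. These satisfy \eqref{range} with $\epsilon/2$ in place of $\epsilon$. We apply Theorem \ref{t4} in each range, using the trivial bound for exceptional roots. The left side of \eqref{primes} is then
$$\ll x^{1-\epsilon/2}L+\frac x{\log x}L^{1-\epsilon/4}+\frac x{\log x}L^{1-\delta}+x^{1-\delta}L.$$
Since $L\le x^{1/2}$, we obtain \eqref{primes} with $\delta_2=\min(\epsilon/4,\delta)$.

For (a) we apply \eqref{primes} $d$ times. The $i$-th time, $\nu_\ell$ is the $i$-th root of $f$ modulo $\ell$ and $\beta_\ell=1$, with $\beta_\ell=0$ if there is no such root. This gives
$$\sum_{p\le x}\ \sum_{\ell\le L,\ \ell\ne p}\rho_h(\ell p)\ll\frac x{\log x}L^{1-\delta_2}.$$
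By \eqref{pit} there are $\gg xL/(\log x\log L)$ fractions. So \eqref{et} with $H=L$ shows that their discrepancy is $O(L^{-\delta_2}\log^2L)$.

For (b) we take $\nu_\ell=0$. Then $\xi=\ell\nu$, where $\nu$ runs over the roots of $f(\ell X)$ modulo $p$ as $\mu$ runs over those of $f$. Moreover $\xi/(p\ell)=\nu/p$. A suitable choice of the arguments of the $\beta_\ell$ turns \eqref{primes} into
$$\sum_{\ell\le L}\Big|\sum_{p\le x,\ p\ne\ell}\ \sum_{f(\ell\nu)\equiv0\bmod p}e\Big(\frac{h\nu}p\Big)\Big|\ll\frac x{\log x}L^{1-\delta_2}.$$
By \eqref{et} the sum of the discrepancies over $\ell\le L$ is $O(L^{1-\delta_2}\log L)$. Hence at most $O(L^{1-\delta_2/2})$ of them exceed $L^{-\delta_2/3}$. \qed

\subsection{Proof of Theorem \ref{t2}}
From now on $\delta=\exp(-2Cd^2)$ is the constant of Theorem \ref{t4} for $\epsilon=1/2$. We apply that theorem once for each of the at most $d$ roots modulo $\ell$, and sum over all $(m,\mu)$. As $M^{1-\delta}N\le MN^{1-\delta}$, we get
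\begin{equation}\label{typeII}
\sum_{m\sim M}\ \max_{I\subset(N,2N]}\ \max_{|z|\le M}\Big|\sum_{\ell\in I,\ \ell\nmid m}\beta_\ell\,\rho_h(m\ell)\,e\Big(\frac z\ell\Big)\Big|\ll MN^{1-\delta}
\end{equation}
for $1\le|h|\le M$ and $(\log M)^{3/2}\le N\le M^{1/(2d)}$.

Put $y_1=(\log x)^{1/\delta}$ and $y_2=x^{1/(4d)}$. For any $|\alpha_m|,|\beta_\ell|\le1$ we claim that
\begin{equation}\label{bilinear}
\sum_{y_1<\ell\le y_2}\ \sum_{m\le x/\ell,\ \ell\nmid m}\alpha_m\beta_\ell\,\rho_h(m\ell)\ll\frac x{\log x}.
\end{equation}
Indeed the terms with $m\le x^{1/2}$ contribute $O(x^{1/2}y_2)$. The others fall into dyadic ranges with $MN\le x$ and $N\ge y_1$, and by \eqref{typeII} they contribute $O(xy_1^{-\delta})$.

To introduce a prime factor in the first sum of the theorem we use Ramar\'e's identity, see \cite[Section 17.3]{FI}. Let $\omega^*(q)$ be the number of primes in $(y_1,y_2]$ dividing $q$, and take
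$$\alpha_m=\frac{g(m)}{1+\omega^*(m)},\qquad\beta_\ell=g(\ell).$$
Then \eqref{bilinear} counts $g(q)\rho_h(q)$ with a weight between $0$ and $1$. The weight equals $1$ unless $\omega^*(q)=0$ or $\ell^2\mid q$ for some $\ell>y_1$. By \eqref{ht} and \eqref{mertens}, the sum of $\rho(q)$ over these remaining $q\le x$ is
$$\ll x\frac{\log y_1}{\log y_2}+\sum_{\ell>y_1}\frac x{\ell^2}\ll\frac{x\log\log x}{\log x}.$$
This proves the first bound.

For the second bound we take $\beta_\ell=1$, and for $\alpha_m$ the indicator function of the primes larger than $y_2$. The products $\ell p$ not covered by \eqref{bilinear} contribute
$$\ll y_2^2+\frac x{\log x}\Big(\sum_{\ell\le y_1}\frac1\ell+\sum_{y_2<\ell\le x^{1/2}}\frac1\ell\Big)\ll\frac{x\log\log\log x}{\log x}.$$
By \eqref{pit} and \eqref{mertens} there are $\gg x\log\log x/\log x$ roots to the moduli $\ell p\le x$. So the equidistribution follows from Weyl's criterion. \qed

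\section{Treating the large prime factors}
In this section $n$ runs over the integers in $(x,2x]$, and all proportions refer to this set. Let $s_y(n)$ be the largest divisor of $f(n)$ composed of primes $p\le y$, and put
$$v(n)=\frac{\log s_x(n)}{\log x}.$$
We shall see that $v(n)$ has mean $1$, and is close to an integer whenever $f(n)$ has no large prime factor. This observation underlies the argument of Heath-Brown \cite{HB} and its later versions \cite{Erm,Lee}. These papers construct a small proportion of $n$ with $v(n)>1$. We show instead that $v(n)$ is rarely close to $1$.

\subsection{Preliminaries}
We write
$$R(q)=\#\{n:\ q\mid f(n)\}-\frac{\rho(q)}qx=\sum_{f(\xi)\equiv0\bmod q}\Big(\psi\Big(\frac{x-\xi}q\Big)-\psi\Big(\frac{2x-\xi}q\Big)\Big).$$
Thus $|R(q)|\le\rho(q)$. Summing over prime powers $p^i\ll x^d$ and using \eqref{pit}, we have Chebyshev's formula
\begin{equation}\label{cheb}
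\sum_n\log s_y(n)=x\log y+O(x)\qquad(2\le y\le x).
\end{equation}

Fix $0<b<b'\le1/4$. By \eqref{mertens} and the trivial bound for $R$, the number of primes in $(x^b,x^{b'}]$ dividing $f(n)$ has mean and variance $\log(b'/b)+o(1)$. Hence the proportion of $n$ for which there is no such prime is at most
\begin{equation}\label{tk}
\frac1{\log(b'/b)}+o(1).
\end{equation}

For moduli beyond $x$ we use the following lemma.

\begin{lemma}\label{level}
If $2x\le M^{3/2}$ and $(\log M)^{3/2}\le N\le M^{1/(2d)}$, then
$$\sum_{m\sim M}\ \max_{I\subset(N,2N]}\Big|\sum_{\ell\in I,\ \ell\nmid m}R(m\ell)\Big|\ll MN^{1-\delta/2}.$$
\end{lemma}

\begin{proof}
For each $m$ and for $y\in\{x,2x\}$ apply \eqref{et} with $H=N$ to the points $(y-\xi)/(m\ell)$. There are $O(\rho(m)N)$ of them. After conjugation, the exponential sums are those of \eqref{typeII} with $\beta_\ell=1$ and $z=-hy/m$, and we have $|z|\le NM^{1/2}\le M$. The total is $\ll M+MN^{1-\delta}\log N$.
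\end{proof}

\subsection{The smooth part is rarely close to $x$}
Fix $0<\eta<1/10$ and put
$$b_2=\frac1{4d},\quad b_1=b_2e^{-1/\eta},\quad\zeta=\frac{b_1\delta}{10},\quad\Lambda=\eta^{-3},\quad\kappa=\zeta e^{-\Lambda},\quad\tau=\frac\kappa\eta.$$
Then $\kappa<\tau<\zeta<b_1<b_2\le1/8$.

\begin{lemma}\label{atom}
The proportion of $n$ with $|v(n)-1|\le\kappa$ is at most $8\eta+o(1)$.
\end{lemma}

\begin{proof}
We discard the integers $n$ satisfying one of the following conditions.
\begin{enumerate}
\item $f(n)$ has no prime factor in $(x^{b_1},x^{b_2}]$.
\item $s_{x^\kappa}(n)>x^\tau$.
\item $p^2\mid f(n)$ for some $x^\kappa<p\le x$.
\end{enumerate}
The first two hold for a proportion at most $\eta+o(1)$ each, by \eqref{tk} and \eqref{cheb} respectively. The third holds for $\ll\sum_{x^\kappa<p\le x}(x/p^2+1)=o(x)$ integers.

Let $\cR$ be the set of squarefree integers with all prime factors in $(x^\kappa,x]$. For each remaining $n$ with $|v(n)-1|\le\kappa$ we can write $s_x(n)/s_{x^\kappa}(n)=m\ell$, where
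\begin{equation}\label{pairs}
m\in\cR,\qquad x^{b_1}<\ell\le x^{b_2},\qquad\ell\nmid m,\qquad x^{1-2\tau}\le m\ell\le x^{1+\tau}.
\end{equation}
Note that these conditions imply $m>x^{3/4}$. Every prime factor of $f(n)$ in $(x^\kappa,x^\zeta]$ divides $m$. So the number of these $n$ is at most
$$S=\sum_{m,\ell}\ \sum_{n:\ m\ell\mid f(n)}\Big(1-\frac1\Lambda\#\{x^\kappa<p\le x^\zeta:\ p\nmid m,\ p\mid f(n)\}\Big)^2,$$
the outer sum being over \eqref{pairs}. We expand the square and count $n$ in residue classes. This gives $S=xS_0+S_1$, where $S_0$ collects the main terms and $S_1$ the remainders.

First we bound $S_1$. It is a combination, with bounded coefficients, of the terms $R(mr\ell)$, where $r$ is a product of at most two distinct primes in $(x^\kappa,x^\zeta]$ not dividing $m$. Each value of $mr$ arises from $O(1)$ pairs $(m,r)$, since it has a bounded number of prime factors. For a given pair, $\ell$ runs over the primes of an interval which do not divide $mr$.

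We apply Lemma \ref{level} in dyadic ranges $mr\sim M$, $\ell\sim N$. Here $M\ge x^{3/4}$, $x^{b_1}\le N\le x^{b_2}$ and $MN\le x^{1+3\zeta}$. We get
$$S_1\ll x^{1+3\zeta-b_1\delta/2}\log^2x=o(x).$$

Now we turn to $S_0$. By \eqref{mertens}, uniformly in $m$,
$$\Sigma_m=\sum_{x^\kappa<p\le x^\zeta,\ p\nmid m}\frac{\rho(p)}p=\Lambda+o(1).$$
Therefore
$$S_0=\sum_{m,\ell}\frac{\rho(m\ell)}{m\ell}\Big(1-\frac{2\Sigma_m}\Lambda+\frac{\Sigma_m^2+\Sigma_m}{\Lambda^2}+o(1)\Big)=\Big(\frac1\Lambda+o(1)\Big)\sum_{m,\ell}\frac{\rho(m\ell)}{m\ell}.$$
For fixed $\ell$, the integer $m$ lies in an interval $[Y,Yx^{3\tau}]$ with $Y\ge x^{1/2}$. Writing $\log m=\sum_{p\mid m}\log p$ and using \eqref{pit}, we have
\begin{align*}
\frac{\log x}2\sum_{\substack{m\in\cR\\ Y\le m\le Yx^{3\tau}}}\frac{\rho(m)}m&\le\sum_{m'\in\cR}\frac{\rho(m')}{m'}\sum_{Y\le m'p\le Yx^{3\tau}}\frac{\rho(p)\log p}p\\
&\le(3\tau\log x+O(1))\prod_{x^\kappa<p\le x}\Big(1+\frac{\rho(p)}p\Big).
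\end{align*}
The product is at most $1/\kappa+o(1)$, so the sum over $m$ is at most $6/\eta+o(1)$. The sum of $\rho(\ell)/\ell$ is $1/\eta+o(1)$. Thus $S_0\le6\eta+o(1)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Put $v_0=e^{-4}/4$, $\eta=v_0/100$ and $c=\kappa/(2d)$. Since $\eta$ is absolute, $c$ is an absolute constant times $\delta/d^2$. So $c\ge\exp(-Cd^2)$ after enlarging $C$.

Suppose that $P^+(f(n))\le x^{1+c}$. As $|f(n)|\asymp x^d$, the number $r$ of prime factors of $f(n)$ above $x$, counted with multiplicity, is at most $d$ for large $x$. Moreover
$$d-r-dc+o(1)\le v(n)\le d-r+o(1).$$
Hence $v(n)$ is within $\kappa$ of an integer, and one of the following holds:
$$v(n)\le\kappa,\qquad|v(n)-1|\le\kappa,\qquad v(n)\ge2-\kappa.$$

If $v(n)\le b<1/4$, then $f(n)$ has no prime factor in $(x^b,x^{1/4}]$. By \eqref{tk}, the proportion of $n$ with $v(n)\le\kappa$ is therefore at most $\eta+o(1)$, and the proportion with $v(n)\le v_0$ is at most $1/4+o(1)$.

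Assume now that, for arbitrarily large $x$, at least half of the integers $n$ have $P^+(f(n))\le x^{1+c}$. By Lemma \ref{atom} we can choose a set of proportion $1/2-9\eta+o(1)$ on which $v(n)\ge2-\kappa$. Outside this set there remains a proportion at least $1/4+o(1)$ of all $n$ with $v(n)>v_0$. Since $\kappa\le\eta$, the mean of $v(n)$ is at least
$$(2-\kappa)\Big(\frac12-9\eta\Big)+\frac{v_0}4+o(1)\ge1+6\eta+o(1).$$
But the mean is $1+o(1)$ by \eqref{cheb}. This contradiction proves the theorem. \qed

\end{document}
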